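\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ep}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\begin{document}

\title[The real-analytic closing lemma]{The Real-Analytic Closing Lemma and
Almost Sure Density of Periodic Orbits for Area-Preserving Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the real-analytic closing lemma for area-preserving diffeomorphisms
of closed oriented surfaces. Every such map is a limit, uniformly on a complex
neighborhood of the surface, of maps whose hyperbolic periodic points are
dense. In a rational Hamiltonian isotopy class, the periodic orbits are dense
and equidistributed with probability one, as well as generically. The same
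holds on contact type energy levels with two degrees of freedom, and for
Newton's equation in the plane when only the potential is perturbed. The proof
combines the Weyl laws for spectral invariants with a lemma of Sard type.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $M$ be a closed connected oriented surface with an area form $\omega$ of
total area one. Poincar\'e \cite[\S36]{Po} conjectured that periodic solutions
of the equations of dynamics are dense. For diffeomorphisms preserving
$\omega$, and for the corresponding flows in dimension three, the following
generic forms of this conjecture are known.

\begin{itemize}
\item[D1] Periodic points are dense for $C^1$ generic maps (Pugh \& Robinson
\cite{PR}).

\item[D2] For $C^r$ generic maps, $1\le r\le\infty$, the stable manifolds of
the hyperbolic periodic points have dense union (Franks \& Le Calvez \cite{FL}
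on $S^2$, Xia \cite{Xia} in general). Each of these points has a transverse
homoclinic orbit (Le Calvez \& Sambarino \cite{LS}).

\item[D3] Periodic orbits are dense for $C^\infty$ generic Reeb flows in
dimension three (Irie \cite{I1}), Hamiltonian surface maps (Asaoka \& Irie
\cite{AI}) and area-preserving surface maps (Cristofaro-Gardiner, Prasad \&
Zhang \cite{CPZ}; Edtmair \& Hutchings \cite{EH}).

\item[D4] They are also $C^\infty$ generically equidistributed (Irie \cite{I2}
and Prasad \cite{Pr}, following Marques, Neves \& Song \cite{MNS}). See
\cite{CEP} for stable hypersurfaces, and \cite{LiS} for the distribution of
closed geodesics in a surface.
\end{itemize}

These theorems leave two questions. First, Poincar\'e's equations are real
analytic, and analytic perturbations cannot have small support. Second, a
residual set may have probability zero. For instance, a generic circle
diffeomorphism has a periodic orbit, but in families close to the rotations
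most parameters give none. We show that neither difficulty affects the
conjecture.

A {\em space of perturbations} on a manifold $Q$ is a separable Banach space
$\E$ of bounded smooth real functions, whose norm controls the supremum norm
and every $C^r$ norm on compact sets. It is {\em ample} if it is dense in
$C^\infty(Q)$. For a compact $Q\subset\R^m$, an example is given by the
restrictions of the entire functions
\begin{equation}\label{entire}
\sum a_\alpha x^\alpha \quad\mbox{with}\quad \sum|a_\alpha|\,\alpha!<\infty,
\end{equation}
with the quotient norm. For $Q=\R^m$, multiply these functions by
$e^{-|x|^2}$.

A {\em random element} of $\E$ is an almost surely convergent series
$H_0+\sum\xi_je_j$. Here $H_0\in\E$, the $e_j$ span a dense subspace of $\E$,
and the $\xi_j$ are independent real random variables with densities. A
property holds for {\em almost every} element if it holds with probability one
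for every such series. This covers all nondegenerate Gaussian measures and
implies prevalence in the sense of \cite{HSY}. A property is {\em typical} if
it holds for almost every element and also on a residual set.

The periodic orbits of a map or a flow are {\em equidistributed} if the
normalized area, or Liouville measure, is a weak limit of convex combinations
of the invariant probability measures on periodic orbits. In particular they
are then dense.

An area-preserving diffeomorphism $f$ is {\em rational} if the closed two-form
induced by $\omega$ on its mapping torus has rational periods. Hamiltonian
diffeomorphisms are rational, and so are all area-preserving maps of $S^2$.
Let $\T=\R/\Z$. For a function $H$ on $\T\times M$, let $\phi_H^t$ be its
Hamiltonian isotopy and put $f_H=f\circ\phi_H^1$. Our main result is the
following.

\begin{thm}\label{maps}
Let $f$ be a rational $C^\infty$ area-preserving diffeomorphism of $M$, and
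let $\E$ be an ample space of perturbations on $\T\times M$. For typical
$H\in\E$, the periodic orbits of $f_H$ are equidistributed and the hyperbolic
periodic points of $f_H$ are dense in $M$.
\end{thm}

Some hypothesis on $f$ is needed. By KAM theory, the small Hamiltonian
perturbations of a Diophantine translation of $\T^2$ have no periodic points.
Rational maps are dense, however, and so we obtain a closing lemma in every
isotopy class.

\begin{cor}\label{closing}
Let $M$ and $\omega$ be real analytic, and let $f$ be any real-analytic
diffeomorphism preserving $\omega$. There are real-analytic diffeomorphisms
$g_j$ preserving $\omega$ which converge to $f$ uniformly on a fixed complex
neighborhood of $M$, and each of which has a dense set of hyperbolic periodic
points.
\end{cor}

There is a parallel statement for two degrees of freedom. Let $(N,\Omega)$ be
a symplectic four-manifold, and define the Hamiltonian vector field of $K$ by
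$\Omega(\cdot,X_K)=dK$. A nonempty compact level of $K$ has {\em contact type}
if $\Omega$ has a primitive $\Lambda$ near it with $\Lambda(X_K)>0$.

\begin{thm}\label{flows}
Let $K:N\to\R$ be smooth and proper, and let $\E$ be an ample space of
perturbations on $N$. For typical $H\in\E$, if the zero level of $K-H$ has
contact type, then its periodic orbits are equidistributed.
\end{thm}

This applies to Poincar\'e's analytic Hamiltonians $K_0(I)+\ep K_1(I,\theta)$
on $\R^2\times\T^2$ when the level curve of $K_0$ is a closed curve transverse
to the rays from the origin and $\ep$ is small.

In mechanics one wants to perturb only the potential. Such a perturbation
cannot be localized in phase space, even in the smooth category.

\begin{thm}\label{newton}
Let $Q$ be a connected Riemannian surface, let $W:Q\to\R$ be smooth, proper
and bounded below, and let $\E$ be an ample space of perturbations on $Q$. Fix
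$E\in\R$. For typical $V\in\E$ the following holds. If $E$ is a regular value
of $W+V$ and $\min(W+V)<E<\sup(W+V)$, then the periodic orbits of
$\frac12|p|^2+W+V$ with energy $E$ are equidistributed in the energy level.

In particular, if $Q=\R^2$, then for typical $V$ the periodic solutions of
$\ddot q=-\nabla(W+V)(q)$ are dense in the phase space $\R^4$.
\end{thm}

The method also gives an explicit result for a finite number of parameters,
with no smallness assumption.

\begin{thm}\label{trig}
For Lebesgue almost every trigonometric polynomial $H$ on $\T\times\T^2$ of
degree at most $n$ in each variable, every ball of radius $2/n$ in
$\T\times\T^2$ meets a periodic solution of Hamilton's equations.
\end{thm}

The Floer theory that we use is quoted in Section 2. The idea of
differentiating a Weyl law in a family comes from \cite{MNS} and \cite{I2}.
There the family is first made generic in the smooth category, and then one
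good parameter is selected. We prove in Sections 3 and 4 that the derivative
formula holds in {\em every} smooth family, however degenerate, and that it
gives information at {\em almost every} parameter. Fubini's theorem and the
Hahn--Banach theorem then take the place of local perturbations. Section 6
contains the additional step for Newton's equation, and Section 7 the passage
to residual sets. The last section lists what remains open.

\section{Energy levels and the Weyl law}

Let $K:N\to\R$ be smooth and proper. For a bounded smooth $H$, let $Y_H$ be
the compact set $\{K=H\}$, with the flow of $X_{K-H}$. When this level is
regular, $\mu_H$ denotes its normalized Liouville measure. For a periodic
orbit $\gamma$, let $\delta_\gamma$ be the invariant probability measure on
it. An {\em orbit set} is a finite sum of periodic orbits with positive
integer coefficients. We work in one of two cases.

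\smallskip
{\em The contact case.} The level $Y_H$ has contact type. The {\em action} of
a one-cycle $\Gamma$ near $Y_H$ is $\int_\Gamma\Lambda$.

\smallskip
{\em The suspension case.} Let $f$ be rational. Let
$M_f=[0,1]\times M/(1,x)\sim(0,f(x))$, with the induced two-form $\omega_f$.
Put
$$N=\R\times M_f,\qquad \Omega=d\tau\wedge dt+\omega_f,\qquad K=\tau.$$
Here we only use functions $H$ on $M_f$ that vanish near $t=0$. Then $Y_H$ is
a graph over $M_f$, its flow has $\dot t=1$, and $\mu_H=dt\wedge\omega_f$. The
return map to $t=0$ is $f\circ\phi^1_H$, where $\phi^t_H$ is generated by the
vector field $X_t$ with $\omega(X_t,\cdot)=dH_t$. Given a reference cycle
$\Gamma_0\subset\{\tau=0\}$, an {\em action} of $\Gamma$ is any of the
countably many numbers $\int_Z\Omega$ with $\partial Z=\Gamma-\Gamma_0$.

\smallskip
The next theorem is due to Cristofaro-Gardiner, Hutchings \& Ramos
\cite{CHR}, and concerns the spectral invariants of embedded contact homology.
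All the properties listed are collected in \cite[\S2]{I1}.

\begin{thm}\label{ech}
Let $(Y,\lambda_0)$ be a closed connected contact three-manifold. There are
numbers $d_k>0$, and functions $c_k\ge0$ of the contact forms
$\lambda=e^u\lambda_0$, such that:
\begin{enumerate}
\item $c_k(\lambda)=\int_\Gamma\lambda$ for some orbit set $\Gamma$ of the
Reeb flow of $\lambda$;
\item $e^{\min u}c_k(\lambda)\le c_k(e^u\lambda)\le e^{\max u}c_k(\lambda)$
for all smooth $u$;
\item $c_k(\lambda)/d_k\to(\int_Y\lambda\wedge d\lambda)^{1/2}$ as
$k\to\infty$.
\end{enumerate}
\end{thm}

The corresponding theorem for periodic Floer homology is proved in \cite{CPZ},
and also in \cite{EH} together with \cite{CPPZ}.

\begin{thm}\label{pfh}
In the suspension case there are reference cycles $\Gamma_k$ of degrees
$d_k\to\infty$, and real functions $c_k$ of $H$, such that:
\begin{enumerate}
\item $c_k(H)$ is an action, relative to $\Gamma_k$, of an orbit set of $Y_H$;
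\item $|c_k(H)-c_k(H')|\le d_k\max|H-H'|$;
\item $(c_k(H)-c_k(0))/d_k\to\int_{M_f}H\,dt\wedge\omega_f$ as $k\to\infty$.
\end{enumerate}
\end{thm}

We use both theorems in the following form. Fix $H$ and $G$, and write
$$K_s=K-H-sG,\qquad Y_s=Y_{H+sG},\qquad \mu_s=\mu_{H+sG},$$
for $s$ in a short compact interval $J$ around $0$. In the contact case we
follow one connected component of the level, and still call it $Y_s$.

\begin{lem}\label{weyl}
There are functions $c_k$ on $J$, numbers $d_k>0$ and a smooth function $v$ on
$J$ such that:
\begin{enumerate}
\item $c_k(s)$ is an action of an orbit set of $Y_s$, with reference cycle
independent of $s$ in the suspension case;
\item the functions $(c_k-c_k(0))/d_k$ are uniformly Lipschitz and converge
pointwise to $v-v(0)$;
\item $v'(s)$ has the sign of $\int_{Y_s}G\,d\mu_s$.
\end{enumerate}
\end{lem}

\begin{proof}
The suspension case is immediate. In the contact case, let $\mathcal Z$ be the
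vector field with $\Omega(\mathcal Z,\cdot)=\Lambda$. Then
$dK_s(\mathcal Z)=\Lambda(X_{K_s})>0$. The flow of $\mathcal Z$ identifies
$(Y_s,\Lambda)$ with $(Y_0,e^{u_s}\Lambda)$, where $u_s$ depends smoothly on
$s$. Theorem \ref{ech} gives (1) and (2), with
$v(s)^2=\int_{Y_s}\Lambda\wedge\Omega$. By Stokes' theorem, $v(s)^2-v(0)^2$ is
the signed $\Omega^2$-volume between $Y_0$ and $Y_s$. Its derivative is the
integral of $G$ against the unnormalized Liouville measure of $Y_s$.
\end{proof}

\section{A lemma on critical values}

Suppose that $c(s)$ is a critical value of a smooth function $S(s,\cdot)$ for
each $s$. If the critical point moves smoothly, then $c'=\partial_sS$. We show
that this formula holds almost everywhere with no assumption on the critical
points. The induction on dimension is the usual one from the proof of the
Morse--Sard theorem \cite{Mo}.

\begin{lem}\label{sard}
Let $s,S,a,\Phi_1,\ldots,\Phi_l$ be smooth functions on a manifold $P$, and
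suppose that
\begin{equation}\label{ideal}
dS=a\,ds+\sum_i\Phi_i\beta_i
\end{equation}
for some smooth one-forms $\beta_i$. Let $Z$ be the set of common zeros of the
$\Phi_i$, and let $c$ be a Lipschitz function on an interval $J$. Then for
almost every $\sigma\in J$, every $z\in Z$ with $s(z)=\sigma$ and
$S(z)=c(\sigma)$ satisfies $a(z)=c'(\sigma)$.
\end{lem}

\begin{proof}
Call $z\in Z$ {\em bad} if $S(z)=c(s(z))$, the derivative $c'(s(z))$ exists,
and it differs from $a(z)$. We must show that $s$ maps the bad points to a
null set. We use induction on $\dim P$. In dimension zero $P$ is countable.

Suppose that some $\Phi_i$ vanishes only to finite order at $z\in Z$. In local
coordinates, $z$ then lies on one of the hypersurfaces
$$\{\partial^\alpha\Phi_i=0,\ d\,\partial^\alpha\Phi_i\ne0\}.$$
A countable atlas gives countably many such hypersurfaces, and (\ref{ideal})
restricts to each. The induction hypothesis disposes of these points. Sard's
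theorem disposes of the points where $ds=0$. We are left with the bad points
at which $ds\ne0$ and all the $\Phi_i$ vanish to infinite order.

By changing the signs of $S,a,c$, it is enough to treat those with
$a(z)<c'(s(z))$. Some rational number $m$ lies between these two values. Fix
$m$, and replace $S$, $a$, $c(\sigma)$ by $S-ms$, $a-m$, $c(\sigma)-m\sigma$.
We may thus assume that
$$a(z)<0<c'(s(z)).$$
Near such a point there are coordinates $(s,u)$ with $u\in\R^n$, and
$\partial_sS(z)=a(z)$. These points are therefore covered by countably many
compact coordinate boxes, on each of which $\partial_sS\le-\eta$ for some
$\eta>0$.

The set $\{c'>0\}$ is covered by the countably many sets
$$J_{ij}=\{\sigma\in J\cap[\tfrac ij,\tfrac{i+1}j]:\
c(\sigma')\ge c(\sigma)\mbox{ for all }
\sigma'\in J\cap[\sigma,\sigma+\tfrac1j]\},$$
and $c$ is nondecreasing on each of them. Fix one box and one $J_{ij}$. Let
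$Z'$ consist of the remaining bad points in the box with $s\in J_{ij}$.

Take $(s_1,u_1)$ and $(s_2,u_2)$ in $Z'$ with $s_1\le s_2$. By (\ref{ideal}),
$\partial_uS$ vanishes to infinite order at $(s_1,u_1)$. Taylor's formula
gives
\begin{align*}
0\le c(s_2)-c(s_1)
&=[S(s_2,u_2)-S(s_1,u_2)]+[S(s_1,u_2)-S(s_1,u_1)]\\
&\le-\eta(s_2-s_1)+C|u_2-u_1|^{n+1},
\end{align*}
where $C$ depends only on the box. Hence
$|s_2-s_1|\le C\eta^{-1}|u_2-u_1|^{n+1}$ on $Z'$. Cut the range of $u$ into
$O(\delta^{-n})$ cubes of side $\delta$. This covers $s(Z')$ by
$O(\delta^{-n})$ intervals of length $O(\delta^{n+1})$, so $s(Z')$ is null.
\end{proof}

\section{One-parameter families}

We keep the notation of Lemma \ref{weyl}. Integrals over orbits are taken with
respect to the time of the Hamiltonian flow.

\begin{lem}\label{deriv}
For each $k$ and almost every $s\in J$, there is an orbit set $\Gamma$ of
$Y_s$ with $c_k'(s)=\int_\Gamma G\,dt$.
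\end{lem}

\begin{proof}
Let $\gamma$ be a periodic orbit of $Y_{s_0}$, possibly multiply covered. A
small hypersurface of $N$ transverse to $\gamma$ meets the nearby levels in
disks. Parametrize these by $z\in\R^2$, smoothly in $s$. Following $\gamma$
gives return maps $P_s$. Put $\Phi(s,z)=P_s(z)-z$.

Let $\ell(s,z)$ be the loop in $Y_s$ formed by the orbit segment from $z$ to
$P_s(z)$ and the straight segment back to $z$. Let $a(s,z)$ be the integral of
$G$ over the orbit segment. Let $S(s,z)$ be a continuous choice of action of
$\ell(s,z)$.

If $\xi$ is the variation of the loop caused by a variation of $(s,z)$, the
variation of $S$ is $\int\Omega(\xi,\dot\ell)$. Since the loop stays in
$\{K_s=0\}$, along the orbit segment we have
$$\Omega(\xi,X_{K_s})=dK_s(\xi)=G\,ds.$$
Along the straight segment, $\dot\ell$ is a combination of the two components
of $\Phi$ with smooth coefficients. Therefore (\ref{ideal}) holds. The zeros
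of $\Phi$ are the periodic orbits near $\gamma$, and there $a$ is the integral
of $G$ over the orbit.

For an orbit set with several components, use one variable $z$ for each
component and add the functions $S$ and $a$. An orbit set with $l$ components
is specified by a point of $J\times(N\times\R)^l$, which records the
parameter, the initial points and the periods. This space is second countable.
So countably many such charts, with countably many choices of action in each,
account for all orbit sets and all their actions. Apply Lemma \ref{sard} to
each of them with $c=c_k$, and use Lemma \ref{weyl}(1).
\end{proof}

\begin{lem}\label{line}
For almost every $s\in J$ with $\int_{Y_s}G\,d\mu_s>0$, there is a periodic
orbit $\gamma$ of $Y_s$ with $\int_\gamma G\,dt>0$.
\end{lem}

\begin{proof}
Let $B$ be the set of parameters with $\int_{Y_s} G\,d\mu_s>0$ and no such
orbit. The existence of an orbit with period at most $j$ and
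$\int_\gamma G\,dt\ge1/j$ is a closed condition, so $B$ is a Borel set. By
Lemma \ref{deriv}, $c_k'\le0$ almost everywhere on $B$.

By Lemma \ref{weyl}(2), the functions $c_k'/d_k$ are uniformly bounded, and
their integrals over any interval converge to that of $v'$. The same is then
true over any Borel set. Hence
$$\int_Bv'\,ds=\lim_{k\to\infty}\frac1{d_k}\int_Bc_k'\,ds\le0.$$
But $v'>0$ on $B$, so $B$ has measure zero.
\end{proof}

Lemma \ref{line} also holds for a disconnected level, since a positive
integral is positive on some component.

\section{Random perturbations}

Let $\E$ be a space of perturbations on $N$, not necessarily ample. In the
contact case let $\U\subset\E$ be the open set on which $Y_H$ has contact
type. In the suspension case assume that $\E$ consists of functions on $M_f$
vanishing near $t=0$, and let $\U=\E$.

\begin{lem}\label{random}
Almost every $H\in\U$ has the following property. For every $G\in\E$,
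\begin{equation}\label{test}
\int G\,d\mu_H>0\quad\Longrightarrow\quad
\sup_\gamma\int G\,d\delta_\gamma\ge0,
\end{equation}
where $\gamma$ runs over the periodic orbits of $Y_H$.
\end{lem}

\begin{proof}
Fix a random element $H_0+\sum\xi_je_j$. Let $G$ be a nonzero rational
combination of $e_1,\ldots,e_m$. Let $B_G$ be the set of $H\in\U$ for which
$\int G\,d\mu_H>0$ and $\int_\gamma G\,dt\le0$ for all $\gamma$. As before,
$B_G$ is a Borel set. By Lemma \ref{line}, it meets every line parallel to $G$
in a null set.

Fix all the $\xi_j$ with $j>m$. By Fubini's theorem, the vectors
$(\xi_1,\ldots,\xi_m)$ that give an element of $B_G$ form a Lebesgue null set.
Thus $B_G$ has probability zero, and so has the union of the countably many
$B_G$. Outside this union, (\ref{test}) holds for a dense set of $G\in\E$. It
extends to all $G\in\E$ by uniform approximation.
\end{proof}

\begin{lem}\label{hb}
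Let $H$ satisfy (\ref{test}). Let $\pi:Y_H\to A$ be a continuous map to a
compact metric space. Suppose that $u\circ\pi$ is a uniform limit on $Y_H$ of
elements of $\E$, for every $u\in C^0(A)$. Then the closed convex hull of the
$\delta_\gamma$ contains a measure $\nu$ with $\pi_*\nu=\pi_*\mu_H$.
\end{lem}

\begin{proof}
The image of this hull under $\pi_*$ is compact and convex. Suppose that it
does not contain $\pi_*\mu_H$. By the Hahn--Banach theorem, after adding a
constant and rescaling, there is $u\in C^0(A)$ with
$$\int u\circ\pi\,d\mu_H\ge1,\qquad
\int u\circ\pi\,d\delta_\gamma\le-1\quad\mbox{for all }\gamma.$$
Any $G\in\E$ within $1/2$ of $u\circ\pi$ on $Y_H$ violates (\ref{test}).
\end{proof}

\section{Newton's equation}

In this section $Y=\{\frac12|p|^2+W=E\}\subset T^*Q$ is a compact regular
energy level with $\min W<E<\sup W$. We write $X$ for the Hamiltonian vector
field and $\pi:Y\to Q$ for the projection.

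It is classical that $Y$ has contact type. Indeed, the form
$\Lambda=p\,dq-\ep\,d(p(\nabla W))$ satisfies
$$\Lambda(X)=|\dot q|^2+\ep|\nabla W|^2-\ep\nabla^2W(\dot q,\dot q),$$
which is positive on $Y$ for small $\ep>0$.

Perturbations of the potential only detect the projection of a measure to $Q$.
The next lemma shows that this is enough. For geodesic flows, the recursion in
its proof is the one between fiberwise Fourier modes that was used by Flaminio
\cite{Fl}; see also \cite{BLP}, and \cite{Han} for measures with uniform
projection. Here we use the forbidden region $\{W>E\}$ to make each mode
vanish.

\begin{lem}\label{moments}
Let $\sigma$ be a finite signed measure on $Y$ which is invariant under the
flow and under $(q,p)\mapsto(q,-p)$. If $\pi_*\sigma=0$, then $\sigma=0$.
\end{lem}

\begin{proof}
Take an isothermal coordinate $w=q_1+iq_2$, in which the metric is
$e^{2u}|dw|^2$. Put $\zeta=p_1+ip_2$ and $\rho=2e^{2u}(E-W)$. The level is
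$|\zeta|^2=\rho$. On it $e^{2u}X$ is the Hamiltonian vector field of
$\frac12(|\zeta|^2-\rho)$, that is,
$$\dot w=\zeta,\qquad \dot\zeta=\rho_{\bar w}.$$
For $k\ge0$, consider the complex measure $m_k=\pi_*(\zeta^ke^{-2u}\sigma)$ on
the chart. Let $h$ be a smooth function with compact support in the chart.
Invariance gives $\int X(h\zeta^{k+1})\,d\sigma=0$, which reads
\begin{equation}\label{rec}
\int h_w\,dm_{k+2}
+\int\big(\rho h_{\bar w}+(k+1)\rho_{\bar w}h\big)\,dm_k=0.
\end{equation}

By hypothesis $m_0=0$, and $m_k=0$ for odd $k$. Suppose that $m_k=0$ in every
chart. Then (\ref{rec}) says that $\partial_wm_{k+2}=0$, so $m_{k+2}$ has an
antiholomorphic density, by Weyl's lemma. A change of isothermal coordinate
multiplies $m_{k+2}$, or its conjugate, by a nowhere zero function. Hence the
points near which $m_{k+2}$ vanishes form a well defined subset of $Q$, which
is open and closed. It contains the nonempty set $\{W>E\}$. As $Q$ is
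connected, $m_{k+2}=0$ in every chart.

Thus $\sigma$ annihilates all the functions $h\zeta^k$ and $h\bar\zeta^k$.
Since $\zeta\bar\zeta=\rho$ on $Y$, it annihilates $h$ times any polynomial in
$p$. The Stone--Weierstrass theorem gives $\sigma=0$.
\end{proof}

\section{Nondegenerate orbits}

We first put the three settings in the form of Section 5. Theorem \ref{flows}
is already in that form. For Theorem \ref{newton}, take
$K=\frac12|p|^2+W-E$ and $H=-V\circ\pi$.

For Theorem \ref{maps}, fix a smooth nondecreasing $b:[0,1]\to[0,1]$ equal to
$0$ near $0$, to $1$ near $1$, and to $t$ near $1/2$. Replace each $H\in\E$ by
$\tilde H(t,x)=b'(t)H(b(t),x)$. This is a function on $M_f$, and it has the
same time-one map as $H$. For fixed $H$ put
$$\bar G(x)=\int_0^1G(t,\phi^t_H(x))\,dt.$$
The mean of $\tilde G$ over a periodic orbit of $Y_{\tilde H}$ is the mean of
$\bar G$ over the corresponding orbit of $f_H$. Also
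$\int\tilde G\,d\mu_{\tilde H}=\int_M\bar G\,\omega$. The map $G\mapsto\bar G$
is continuous from $C^\infty(\T\times M)$ onto $C^\infty(M)$, as one sees by
taking $G=b'(t)\,u\circ(\phi^t_H)^{-1}$. Therefore
\begin{equation}\label{dense}
\{\bar G:G\in\E\}\ \mbox{ is dense in }C^\infty(M).
\end{equation}

A periodic orbit is {\em nondegenerate} if its linearized return map does not
have the eigenvalue $1$. Such an orbit survives small perturbations. The two
lemmas below obtain nondegeneracy inside $\E$ by approximating finitely many
smooth perturbations, in the spirit of Broer \& Tangerman \cite{BT}.

\begin{lem}\label{persist}
In each of the three settings, let $H\in\U$ and let
$\gamma_1,\ldots,\gamma_l$ be distinct periodic orbits of $Y_H$, taken with
their least periods. There are $H'\in\U$ arbitrarily close to $H$ which have
nondegenerate periodic orbits arbitrarily close to $\gamma_1,\ldots,\gamma_l$,
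as parametrized loops.
\end{lem}

\begin{proof}
We first find a function $\psi\ge0$ in the $C^\infty$ closure of $\E$ which
vanishes on all the $\gamma_i$ and satisfies
\begin{equation}\label{hess}
\int_{\gamma_i}\mathrm{Hess}\,\psi(\xi,\xi)\,dt>0
\end{equation}
whenever $\xi$ is a solution of the linearized equation along $\gamma_i$ that
is tangent to $Y_H$ and is not a multiple of the vector field. In Theorems
\ref{maps} and \ref{flows}, cut off the squared distance to $\gamma_i$ near
one point of $\gamma_i$, and add over $i$. In the suspension case use the
distance in $M_f$ and a point with $t=1/2$.

In Theorem \ref{newton}, consider the projections of the orbits to $Q$, away
from the points of zero velocity. Two branches that are tangent at a point
coincide, by uniqueness and reversibility. So each projected orbit has a short
arc near which the union of all the projections is just that arc. Cut off the
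squared distance to this arc near its midpoint, and add over $i$. If the
integral in (\ref{hess}) vanishes, then $\xi$ projects to $\alpha(t)\dot q(t)$
on some time interval. The variation of the energy is then
$\dot\alpha|\dot q|^2$, and it is zero. So $\alpha$ is constant, and $\xi$ is
a multiple of the vector field on that interval, hence everywhere.

Now choose sections through the $\gamma_i$ as in Lemma \ref{deriv}. Let $P_G$
be the product of the $l$ return maps of $Y_{H+G}$. It is defined near
$0\in\R^{2l}$, and $P_0(0)=0$. Put
$$\Phi_G(s,z)=P_{sG}(z)-z,\qquad L=DP_0(0)-I,$$
and let $\Pi$ be a linear projection with kernel $\mathrm{im}\,L$. Since
$\psi$ and $d\psi$ vanish on the orbits, $\Phi_\psi(s,0)=0$. The map
$G\mapsto\Pi\,\partial_s\Phi_G(0,0)$ is linear, continuous and of finite rank,
and it vanishes at $\psi$. Hence $\psi$ is a $C^\infty$ limit of elements
$G\in\E$ in its kernel. For $G$ in this kernel,
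$$\Psi_G(s,y)=s^{-1}(I-\Pi)\Phi_G(s,sy)+s^{-2}\,\Pi\Phi_G(s,sy)$$
extends smoothly to $s=0$ and depends continuously on $G$. We have
$\Psi_\psi(0,0)=0$ and
$$\partial_y\Psi_\psi(0,0)=L+\Pi B,\qquad
B=\partial_s|_{s=0}DP_{s\psi}(0).$$

We claim that $L+\Pi B$ is invertible. If it annihilates $y$, then $Ly=0$ and
$By\in\mathrm{im}\,L$. Since $DP_0(0)$ is symplectic, $\mathrm{im}\,L$ is
symplectically orthogonal to $\ker L$. So the symplectic product of $By$ and
$y$ is zero. On the other hand, let $\xi_s$ be the linearized solution for
$H+s\psi$ along $\gamma_i$ whose initial value is the $i$-th component of $y$.
Then
$$\tfrac d{dt}\Omega(\xi_s,\xi_0)=s\,\mathrm{Hess}\,\psi(\xi_s,\xi_0).$$
Integrate, differentiate at $s=0$ and use $DP_0(0)y=y$. This shows that the
same symplectic product is the sum of the integrals (\ref{hess}). Thus $y=0$.

By the implicit function theorem, for $G\in\E$ in the kernel and close to
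$\psi$, the map $\Psi_G(s,\cdot)$ has a nondegenerate zero $y(s)$ depending
continuously on small $s$. For $s\ne0$, the point $s\,y(s)$ is a nondegenerate
fixed point of $P_{sG}$. Take $H'=H+sG$, with $G$ fixed and $s\to0$.
\end{proof}

\begin{lem}\label{twist}
In the setting of Theorem \ref{maps}, the following holds for typical $H$. No
periodic point of $f_H$ has an eigenvalue which is a root of unity, and every
elliptic periodic point has a nonzero first Birkhoff invariant.
\end{lem}

\begin{proof}
Let $z_0$ have least period $n$ for $f_{H_1}$. In a Darboux chart, and for
$(H,z)$ near $(H_1,z_0)$, let $\mathcal J(H,z)$ be the $3$-jet at $0$ of
$w\mapsto f_H^n(z+w)-z$. It belongs to the manifold of area-preserving
$3$-jets. The jets which fix $0$ and violate the conclusion lie in a countable
union $\Sigma$ of semialgebraic sets of codimension at least three.

The derivative of $f_H^n$ in the direction $G$ is $Df_H^n$ applied to the
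Hamiltonian vector field of $\sum_{j<n}\bar G\circ f_H^j$. The points of the
orbit of $z_0$ are distinct. By (\ref{dense}), the $4$-jet of this sum at
$z_0$ can therefore be prescribed with $G\in\E$.

Fix a random element $H_0+\sum\xi_je_j$. It follows that, for some $m$, the
map $\mathcal J$ is a submersion in the directions $e_1,\ldots,e_m$ on a
neighborhood of $(H_1,z_0)$. Fix the $\xi_j$ with $j>m$. In this neighborhood,
the set of $(\xi_1,\ldots,\xi_m,z)$ mapped into $\Sigma$ is a countable union
of manifolds of dimension at most $m-1$. Its projection to $\R^m$ is null.
Countably many such neighborhoods suffice, so the conclusion holds almost
surely.

The set $\Sigma$ is $\sigma$-compact and $M$ is compact. So the set of $H$
that we have excluded is a countable union of closed sets. Each has empty
interior, because any ball of $\E$ supports a random element. It is therefore
meager.
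\end{proof}

\section{Proof of the main theorems}

{\em Equidistribution for almost every perturbation.} Let $H$ satisfy
(\ref{test}). For Theorem \ref{flows}, apply Lemma \ref{hb} with $\pi$ the
identity.

For Theorem \ref{newton}, apply Lemma \ref{hb} with the projection onto
$\pi(Y_H)\subset Q$. The reversal $(q,p)\mapsto(q,-p)$ permutes the periodic
orbits and preserves $\mu_H$. We may therefore replace the resulting measure
$\nu$ by its average with its reversal. Lemma \ref{moments}, applied to
$\nu-\mu_H$, gives $\nu=\mu_H$.

For Theorem \ref{maps}, suppose that the periodic orbits of $f_H$ are not
equidistributed. The Hahn--Banach theorem gives $u\in C^0(M)$ with
$\int u\,\omega\ge1$ and with mean at most $-1$ on every periodic orbit. By
(\ref{dense}) there is $G\in\E$ with $|\bar G-u|<1/2$. Then $\tilde G$
violates (\ref{test}).

\smallskip
{\em Equidistribution on a residual set.} Choose a metric for the weak
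topology on probability measures. Let $\U_j$ be the set of $H\in\U$ for which
some convex combination of measures on nondegenerate periodic orbits is at
distance less than $1/j$ from $\mu_H$. This set is open. Equidistribution
holds for almost every $H$, hence for a dense set of $H$. Lemma \ref{persist}
then shows that $\U_j$ is dense in $\U$. On $\bigcap_j\U_j$ the periodic
orbits are equidistributed. In the suspension case, equidistribution for $f_H$
and for its suspension flow are equivalent.

This proves Theorem \ref{flows} and the equidistribution statements of
Theorems \ref{maps} and \ref{newton}. For the last statement of Theorem
\ref{newton}, apply the first one to all rational $E$. The regular values of
the proper function $W+V$ form an open dense set. So the regular levels of
rational energy have dense union in $\R^4$.

\smallskip
{\em Hyperbolic periodic points.} Let $H$ be typical, so that the periodic
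points of $f_H$ are dense and Lemma \ref{twist} applies. We must approximate
each elliptic point $z$, of period $n$, by hyperbolic ones. The argument is
classical. By Moser's twist theorem \cite{SM}, every neighborhood of $z$
contains an $f_H^n$-invariant annulus whose boundary circles have different
irrational rotation numbers. By the Poincar\'e--Birkhoff theorem, some iterate
of $f_H^n$ has a fixed point in this annulus. The fixed points of that iterate
are interior and nondegenerate, and by the Lefschetz formula their indices add
up to zero. One of them has index $-1$, and it is hyperbolic. Theorem
\ref{maps} follows.

\smallskip
{\em Proof of Corollary \ref{closing}.} By the theorem of Morrey and Grauert,
$M$ embeds analytically in a Euclidean space. The harmonic one-forms $\theta$
of the induced metric are analytic. Let $\phi_\theta$ be the time-one map of
the vector field $\omega$-dual to $\theta$.

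The mapping torus of $f\circ\phi_\theta$ is identified with $M_f$ in such a
way that its two-form becomes $\omega_f+\theta\wedge b'(t)\,dt$. By the
Mayer--Vietoris sequence, the classes of the forms $\theta\wedge b'(t)\,dt$
fill the kernel of $H^2(M_f;\R)\to H^2(M;\R)$. Since $M$ has area one, there
are $\theta_j\to0$ for which $f\circ\phi_{\theta_j}$ is rational, as in
\cite{CPZ,EH}.

Apply Theorem \ref{maps} to these maps, with the space (\ref{entire}) on
$\T\times M$. We get $H_j\to0$ such that
$g_j=f\circ\phi_{\theta_j}\circ\phi^1_{H_j}$ has dense hyperbolic periodic
points. The vector fields of $\theta_j$ and $H_j$ extend holomorphically to a
fixed complex neighborhood of $M$ and tend to zero uniformly there. Hence
$g_j\to f$ uniformly on a smaller fixed neighborhood.

\smallskip
{\em Proof of Theorem \ref{trig}.} Take $f=\mathrm{id}$, and let $\E$ be the
space of trigonometric polynomials of degree at most $n$ in each variable.
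Lemma \ref{random} does not require ampleness, so (\ref{test}) holds for
almost every $H$. Let $\kappa\ge0$ be the Fej\'er--Korovkin kernel, that is,
the multiple of
$$\Big|\sum_{j=1}^n\sin\frac{\pi j}{n+1}\,e^{2\pi ijx}\Big|^2$$
with mean one. It has degree $n-1$, and
$\int_0^1\kappa(x)\cos2\pi x\,dx=\cos\frac\pi{n+1}$. For
$x\in[-\frac12,\frac12]^3$, put
$$G(x)=\kappa(x_1)\kappa(x_2)\kappa(x_3)
\Big(\frac{16}{n^2}-\sum_{i=1}^3(1-\cos2\pi x_i)\Big)-\ep.$$
Then $G\in\E$. Its mean is positive for small $\ep>0$, because
$3\pi^2/2<16$. Since $1-\cos2\pi x_i\ge8x_i^2$, we have $G\le-\ep$ where
$|x|\ge2/n$. By (\ref{test}), some periodic solution enters the ball
$|x|<2/n$. The same argument applies to every translate of $G$. \qed

\section{Remaining problems}

Our density theorems use infinitely many parameters. Lemma \ref{line} applies
to a family with one parameter, but it then provides only one test function.
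We therefore obtain no density statement for the restricted three-body problem
itself, nor for the following simpler model.

\begin{conj}
For almost every value of its parameter, the standard map of $\T^2$ has a
dense set of periodic points.
\end{conj}

Poincar\'e's second conjecture, as formulated in \cite{Xia}, concerns
homoclinic points. Its analytic and almost sure form is not proved here.

\begin{conj}
In the setting of Theorem \ref{maps}, for typical $H$ the homoclinic points of
each hyperbolic periodic point of $f_H$ are dense in its stable and unstable
manifolds.
\end{conj}

The Weyl law detects area, and it does not say to which homoclinic class a
periodic orbit belongs. What Theorem \ref{maps} does give is the analytic and
almost sure form of the density theorem of \cite{FL} and \cite{Xia}: for
typical $H$, the stable manifolds of the hyperbolic periodic points of $f_H$
have dense union, and so do the unstable manifolds.

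\end{document}

**Correction to the source above.** The last line of the bibliography, `\bibitem{F L-placeholder-removed}`, is a typo. Replace it with the remaining entries:

\bibitem{FL} J.~Franks and P.~Le Calvez. Regions of instability for non-twist
maps. {\em Ergodic Theory Dynam.\ Systems}, 23:111--141, 2003.

\bibitem{Han} X.~Han. Invariant measures with uniform projection on surfaces
and billiards. arXiv:2611.18817.

\bibitem{HSY} B.~Hunt, T.~Sauer and J.~Yorke. Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces.
{\em Bull.\ Amer.\ Math.\ Soc.}, 27:217--238, 1992.

\bibitem{I1} K.~Irie. Dense existence of periodic Reeb orbits and ECH spectral
invariants. {\em J.\ Mod.\ Dyn.}, 9:357--363, 2015.

\bibitem{I2} K.~Irie. Equidistributed periodic orbits of $C^\infty$-generic
three-dimensional Reeb flows. {\em J.\ Symplectic Geom.}, 19:531--566, 2021.

\bibitem{LS} P.~Le Calvez and M.~Sambarino. Homoclinic orbits for area
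preserving diffeomorphisms of surfaces. {\em Ergodic Theory Dynam.\ Systems},
42:1122--1165, 2022.

\bibitem{LiS} X.~Li and B.~Staffa. On the equidistribution of closed geodesics
and geodesic nets. arXiv:2205.13694.

\bibitem{MNS} F.~C.~Marques, A.~Neves and A.~Song. Equidistribution of minimal
hypersurfaces for generic metrics. {\em Invent.\ Math.}, 216:421--443, 2019.

\bibitem{Mo} A.~P.~Morse. The behavior of a function on its critical set.
{\em Ann.\ of Math.}, 40:62--70, 1939.

\bibitem{Po} H.~Poincar\'e. {\em Les m\'ethodes nouvelles de la m\'ecanique
c\'eleste}, tome I. Gauthier-Villars, Paris, 1892.

\bibitem{Pr} R.~Prasad. Generic equidistribution of periodic orbits for
area-preserving surface maps. arXiv:2112.14601.

\bibitem{PR} C.~Pugh and C.~Robinson. The $C^1$ closing lemma, including
Hamiltonians. {\em Ergodic Theory Dynam.\ Systems}, 3:261--313, 1983.

\bibitem{SM} C.~L.~Siegel and J.~K.~Moser. {\em Lectures on Celestial
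Mechanics}. Springer, 1971.

\bibitem{Xia} Z.~Xia. Area-preserving surface diffeomorphisms.
{\em Comm.\ Math.\ Phys.}, 263:723--735, 2006.
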